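\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbf H}
\newcommand{\II}{\mathrm{II}}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{The hyperbolic Coxeter polytope of smallest volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Coxeter polytope of the even unimodular Lorentzian lattice $\II_{17,1}$ has smaller volume than every other hyperbolic Coxeter polytope, of any dimension, compact or not, arithmetic or not. This confirms a conjecture of Emery. The proof rests on a study of the facets tangent to a largest inscribed ball.
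\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Coxeter polytope} we mean a convex polytope of finite volume in hyperbolic space $\Hy^n$, $n\ge2$, whose dihedral angles are submultiples of $\pi$. These are the chambers of the lattices generated by reflections. One of them, found by Vinberg, is the chamber $P\subset\Hy^{17}$ of the reflection subgroup of $\PO(\II_{17,1})$. Its diagram is a tree with $19$ nodes and simple edges: two copies of $\wt E_8$, with both extending nodes joined to one further node.

Emery \cite[Corollary~3]{Eme} determined the volume of $P$.

\setcounter{theorem}{-1}
\begin{theorem}\label{thm:emery}
The volume of $P$ is
\[
v_0=\frac{691\cdot3617\cdot\zeta(9)}{2^{38}\cdot3^{10}\cdot5^4\cdot7^2\cdot11\cdot13\cdot17}\approx2.0725\cdot10^{-18}.
\]
\end{theorem}

He conjectured in \cite[\S3]{Eme} that no Coxeter polytope, whatever its dimension, is smaller. The evidence came from the determination of the smallest arithmetic orbifolds \cite{Bel04,BE}. Much less is known without arithmeticity. The smallest hyperbolic orbifold was found for $n=2$ by Siegel \cite{Sie} and for $n=3$ by Gehring, Marshall and Martin \cite{GM,MM}. The smallest non-compact one was found for $n=3$ by Meyerhoff \cite{Mey} and for $n\le9$ by Hild \cite{Hil}. The general lower bounds surveyed in \cite[\S5]{Bel14} decay super-exponentially with $n$. Nor can one appeal to a classification: there are infinitely many Coxeter polytopes in each dimension $n\le19$ \cite{All}, and the largest possible dimension is unknown. Prokhorov's bound $n\le995$ has recently been lowered to $81$ by Guo and Zheng \cite{GZ} and to $57$ by Kolpakov \cite{Kol}; we shall need only the older bound.

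The purpose of this article is to prove the conjecture, together with the uniqueness of the minimizer (Theorem~\ref{thm:main}). The facets tangent to a largest inscribed ball contain a diagram $T$ with $n+1$ nodes, which carries a non-negative solution of a discrete Poisson equation. If the ball is large, the polytope is large. If $T$ contains a small affine diagram, the polytope has a large cusp. When neither happens, the equation bounds the size of $T$ and leads to $P$.

The diagram $T$ is introduced in \S\ref{sec:main}. The two volume estimates are proved in \S\ref{sec:ball} and \S\ref{sec:cusp}. They adapt sphere packing arguments of Rogers \cite{Rog} and Blichfeldt \cite{Bli}; packing bounds in cusps were already the tool of \cite{Mey,Hil}. In \S\ref{sec:degrees}--\ref{sec:end} we determine $T$. No computer enumeration is involved: the numerical values are evaluations of explicit formulas, rounded in the safe direction.

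\section{Main result and the tangent diagram}\label{sec:main}

\begin{theorem}\label{thm:main}
Every Coxeter polytope $Q\subset\Hy^n$ satisfies $\vol(Q)\ge v_0$. Equality holds only if $n=17$ and $Q$ is isometric to $P$.
\end{theorem}

From Theorem~\ref{thm:emery} we use only that $\log v_0<-40.71$.

We identify the facets of $Q$ with their outward unit normals $e_i\in\R^{n,1}$, and with the nodes of the Coxeter diagram. The \emph{weight} $b_{ij}=-2(e_i,e_j)$, $i\ne j$, is $2\cos(\pi/m)$ for an edge with label $m$, and is at least $2$ if the facets do not meet. An edge is \emph{simple} if its weight is $1$, and \emph{pendant} if one of its ends is a leaf. We put $\phi=2\cos(\pi/5)$. Subdiagrams are induced, and \emph{affine} means connected and parabolic. We use the following facts.

\begin{enumerate}
\item[(a)] A face of codimension $k$ that meets $\Hy^n$ lies in $k$ facets, which form an elliptic diagram. The facets through an ideal vertex form a disjoint union of affine diagrams of total rank $n-1$, and every affine subdiagram is a component of such a union. A minimal non-elliptic diagram is affine or is one of Lann\'er's diagrams \cite{Vin85}.
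\item[(b)] We have $n\le29$ if $Q$ is compact \cite{Vin84}, and $n\le995$ in general \cite{Pro,Kho}.
\item[(c)] If $n\ge32$, all finite labels are $3$, $4$ or $6$. Indeed, a face whose diagram has no component $A_k$ or $D_5$ is a Coxeter polytope, by a theorem of Borcherds (\cite[Example~5.6]{Bor}, \cite[Theorem~2.2]{All}). An edge with any other finite label lies in no affine diagram, so it defines a compact Coxeter polytope of dimension $n-2$, and (b) applies.
\end{enumerate}

For $x\in Q$, the number $-(e_i,x)$ is the hyperbolic sine of the distance from $x$ to the hyperplane $e_i^\perp$. The function $\min_i-(e_i,x)$ tends to $0$ in the cusps, so it attains its maximum $s$ at some point, which we fix and call $x$. The facets with $(e_i,x)=-s$ are called \emph{tangent}. We put
\[
\sigma=s^{-2},\qquad N=n+1 .
\]

\begin{lemma}\label{lem:T}
There is a set $T$ of $N$ linearly independent tangent facets, and there are numbers $a_i\ge0$ $(i\in T)$, such that
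\begin{equation}\label{eq:poisson}
\sum_{j\ne i}b_{ij}a_j=2a_i+2\quad(i\in T),\qquad \sum_{i\in T}a_i=\sigma .
\end{equation}
The Gram matrix $G$ of $T$ satisfies
\begin{equation}\label{eq:psd}
y^tGy\ge-\Big(\sum y_i\Big)^2\Big/\sigma\qquad(y\in\R^T).
\end{equation}
Two disjoint non-elliptic subdiagrams of $T$ are joined by an edge, and $T$ is connected.
\end{lemma}

\begin{proof}
Suppose that $0\ne v\in x^\perp$ satisfies $(e_i,v)\le0$ for all tangent $e_i$. Then $x\cosh t+v\sinh t$ is farther than $x$ from these facets, which contradicts maximality for small $t>0$. Hence the projections $u_i=e_i-sx$ of the tangent facets positively span $x^\perp$. It follows that the tangent facets span $\R^{n,1}$ and that $x$ lies in the cone they generate. By Carath\'eodory's theorem, $x=s\sum a_ie_i$ with $a_i\ge0$ for some basis $T$ of tangent facets. Pairing with $e_i$ and with $x$ gives \eqref{eq:poisson}. Inequality \eqref{eq:psd} says that $\sum y_iu_i$ has non-negative norm.

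Two independent vectors of non-positive norm cannot be orthogonal, which proves the assertion on subdiagrams. Since $Ga=-\one$, every component of $T$ is non-elliptic, so there is only one.
\end{proof}

For a simplex, $\sigma=-\one^tG^{-1}\one$ is the known formula for the inradius (cf.~\cite{Jac}).

We say that $T$ \emph{dominates} a weighted graph $Y$ if the nodes of $Y$ can be embedded in $T$ so that no weight decreases. If $y=-G_Y^{-1}\one$ is positive, then \eqref{eq:psd} gives $\sigma\le\sum y_i$. This applies to all graphs in Table~\ref{tab:sigma}. There $[p,q,\dots]$ is the path with labels $p,q,\dots$, and $O_k$ is the $k$-cycle with one label $4$ and all other edges simple. The graph $Y_j$ is the path $[5,3,\dots,3]$ with nodes $0,\dots,j$, with two leaves joined to the node $j$ by simple edges. Finally, $S_1$ and $S_2$ are the stars with weights $(1,1,2)$ and $(\sqrt2,\sqrt2,\sqrt3)$.

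\begin{table}[ht]
\small
\[
\begin{array}{cccccccccc}
O_3&O_4&O_5&S_1&S_2&Y_1&Y_2&Y_3&Y_4&Y_5\\\hline
21&35&51&15&12&49&83&121&158&190
\end{array}
\]
\[
\begin{array}{ccccc}
[4,5]&[7,3]&[7,3,3]&[3,7,3]&[3,5,3]\\\hline
39&92&54&28&75
\end{array}
\]
\[
\begin{array}{cccc}
[3,5,3,3]&[5,3,4]&[5,3,3,3]&[5,3,3,3,3]\\\hline
56&73&361&246
\end{array}
\]
\caption{Upper bounds for $\sigma$ when $T$ dominates the given graph.}\label{tab:sigma}
\end{table}

\section{Volume around the inscribed ball}\label{sec:ball}

We write $V_n$ for the volume of the Euclidean unit ball. The next result is a hyperbolic analogue of Karasev's observation \cite{Kar} that Rogers's dissection \cite{Rog} proves Vaaler's theorem on sections of the cube.

\begin{prop}\label{prop:cube}
For every $\sigma_0\ge\sigma$,
\[
\vol(Q)\ge\Big(1+\frac{2n}{3\sigma_0}\Big)^{-1/2}\left(\frac4{\sigma_0}\cdot\frac{\sigma_0+\pi n/(2e)}{\sigma_0+2n/3}\right)^{n/2}.
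\]
\end{prop}

\begin{proof}
Put $t=\sigma_0^{-1/2}\le s$ and $\tau=nt^2$, and use the Klein model centered at $x$. Let $J$ be the elliptic diagram of a face of codimension $k$. Then $G_J^{-1}=\sum_{m\ge0}(I-G_J)^m\ge I$ entrywise. So the distance $\delta$ from $x$ to the face satisfies $\sinh^2\delta\ge kt^2$, and the Euclidean distance is at least $\rho_k$, where $\rho_k^2=kt^2/(1+kt^2)$. The last bound also holds for ideal vertices.

For a flag of faces $F_1\supset\dots\supset F_n$, let $p_k$ be the point of $F_k$ nearest to $0$. The non-degenerate simplices $\Delta=[0,p_1,\dots,p_n]$ tile $Q$, and $p_i\cdot p_j\ge|p_i|^2\ge\rho_i^2$ for $i\le j$. Let $\Delta_0=[0,q_1,\dots,q_n]$ be a simplex with $q_i\cdot q_j=\rho_i^2$ for $i\le j$. The linear map $L\colon q_k\mapsto p_k$ does not decrease norms on the cone over $\Delta_0$. The hyperbolic density $(1-|z|^2)^{-(n+1)/2}$ increases with $|z|$, so $\vol(\Delta)\ge|\det L|\vol(\Delta_0)$. The solid angle $\theta$ at $0$, as a fraction of the sphere, is the integral of $e^{-\pi|z|^2}$ over the cone, so $\theta(\Delta)\le|\det L|\,\theta(\Delta_0)$. Summing over the flags gives $\vol(Q)\ge\vol(\Delta_0)/\theta(\Delta_0)$.

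To evaluate this ratio, take the point $x'=(t,\dots,t,\sqrt{1+\tau})\in\Hy^n$. Its projections to the intersections of the $n$ coordinate hyperplanes are the vertices of a cell made of $n!$ copies of $\Delta_0$. In the standard Klein model this cell is the cube $[0,t/\sqrt{1+\tau}]^n$. By Jensen's inequality its volume is at least
\[
t^n(1+\tau)^{1/2}(1+2\tau/3)^{-(n+1)/2}.
\]
Its tangent cone at $x'$ is spanned by vectors with Gram matrix $(\delta_{ij}+t^2)$. With $u$ uniform on the unit sphere, its solid angle is therefore
\[
2^{-n}(1+\tau)^{1/2}\,\mathbb E\,(1+t^2\|u\|_1^2)^{-n/2}.
\]
Stirling's formula gives $\mathbb E\|u\|_1^{-n}=2^n/(n!\,V_n)\le(2e/\pi n)^{n/2}$. By the reverse Minkowski inequality for the exponent $-n/2$, the expectation above is at most $(1+\pi\tau/(2e))^{-n/2}$. Dividing, we obtain the result.
\end{proof}

\begin{cor}\label{cor:cube}
If $\sigma\le\sigma_0$ and $N\le N_0$ for one of the following pairs, then $\vol(Q)>v_0$.
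{\small
\[
\begin{array}{c|ccccccccccccc}
\sigma_0&3.74&3.8&4&4.5&6&10&13&21&49&60&190&246&361\\\hline
N_0&996&724&469&228&121&69&53&44&32&30&21&20&19
\end{array}
\]}
\end{cor}

\begin{proof}
For $\sigma_0\le21$, replace the last bracket in Proposition~\ref{prop:cube} by its lower bound $3\pi/(e\sigma_0)$. In all cases the resulting bound decreases with $n$, and at $n=N_0-1$ its logarithm exceeds $-40.6$.
\end{proof}

\section{Volume of a cusp}\label{sec:cusp}

Suppose that $Q$ has an ideal vertex, and place it at $\infty$ in the upper half-space model. Put $d=n-1$. The vertical facets, called \emph{walls}, cut out a product of simplices $A=\prod A_X\subset\R^d$, with one factor for each affine component $X$. Every other facet $e$ lies on a hemisphere with center $c_e$ and radius $r_e$. We scale so that $\max r_e=1$. The center $c_e$ lies in $A$, at distance $r_eb_{ej}/2$ from the wall $j$; this distance is either $0$ or at least $r_e/2$. Since $(e,f)\le0$, we also have
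\begin{equation}\label{eq:apart}
|c_e-c_f|^2\ge r_e^2+r_f^2\qquad(e\ne f).
\end{equation}

For an affine diagram $X$, let $\sum m_je_j$ be its isotropic vector, normalized by $\min m_j=1$. Each $m_j$ is $1$ or at least $\sqrt2$. Put $h_X=\sum m_j$. If $z_j$ is the distance to the wall $j$, then $\ell_X=2\sum m_jz_j$ is constant on $A_X$, and $A_X$ has inradius $\ell_X/(2h_X)$. Evaluating at $c_e$ gives
\begin{equation}\label{eq:level}
\ell_X=r_e\sum_{j\in X}m_jb_{ej}.
\end{equation}
Taking $r_e=1$, we see that $\ell_X=1$ or $\ell_X\ge\sqrt2$.

Let $k$ be the rank of $X$ and $W_X$ its finite Weyl group. Let $\delta_X$ be the determinant of its translation lattice, scaled to minimal norm $2$. Then
\[
\vol(A_X)=(\nu_X\ell_X)^k,\qquad\nu_X^k=2^{-k/2}\sqrt{\delta_X}\,/\,|W_X| ,
\]
with the following values.
{\small
\[
\begin{array}{c|cccc}
X&\wt A_k&\wt B_k&\wt C_k&\wt D_k\\\hline
h_X&k+1&2k-2+\sqrt2&2+(k-1)\sqrt2&2k-2\\
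\delta_X&k+1&4&2^k&4
\end{array}
\]
\[
\begin{array}{c|ccccc}
X&\wt E_6&\wt E_7&\wt E_8&\wt F_4&\wt G_2\\\hline
h_X&12&18&30&6+3\sqrt2&3+\sqrt3\\
\delta_X&3&2&1&4&3
\end{array}
\]}
Define the non-increasing function $\nu(h)=\min_X\nu_X\max(1,h_X/h)$. Along each of the four series $\nu_X$ decreases and $h_X\nu_X$ increases, so two members of each series suffice to compute it. We find the lower bounds
\begin{equation}\label{eq:nu}
\begin{array}{c|ccccccc}
h&6&8&10&10.25&12&16&18\\\hline
\nu(h)&.2258&.179&.1478&.1443&.1269&.0994&.0886
\end{array}
\end{equation}
Moreover $\nu_X\ge0.0554$ in rank at most $14$, and $\nu_X\ge0.0886$ in rank at most $8$ unless $X=\wt E_8$.

For a cocompact reflection group of $\R^d$, let $\Phi$ be the set of unit normals of its mirrors, and let $\Omega=\{z: z\cdot\beta\le\frac12\text{ for all }\beta\in\Phi\}$. Let $I_d$ be the minimum of $\int_\Omega(1-|z|^2)_+\,dz$ over all such groups, and put $K_d=V_d/I_d$.

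\begin{lemma}\label{lem:I}
We have
\[
I_d\ge2^{-d/2}\Big(1-\frac d{24}\Big)\quad(d\le22),\qquad
I_d\ge\frac2{d+2}\Big(\frac{12}{d+2}\Big)^{d/2}\quad(d\ge23).
\]
Moreover $K_d\le160$ for $37\le d\le47$, and $K_d\le d+2$ for $d\ge48$.
\end{lemma}

\begin{proof}
Each irreducible factor of $\Omega$, of rank $k$, contains a body that is star-shaped about $0$, has volume $2^{-k/2}$, and on which the mean of $|z|^2$ is at most $k/24$. For the types $B$, $C$, $D$ take the cube $|z_i|\le2^{-3/2}$, and for $F_4$, $G_2$ take a ball. For the types $A$, $E$ the factor is the Voronoi cell of the root lattice scaled to minimal norm $1$. Its volume is at least $2^{-k/2}$ and its normalized second moment is at most $1/12$ \cite[Ch.~21]{CS}, so a homothetic copy will do. Shrinking the product of these bodies by $\theta\le1$ gives $I_d\ge2^{-d/2}\theta^d(1-\theta^2d/24)$. Take $\theta^2=\min(1,24/(d+2))$.

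For $d\ge15$ we have $|\Phi|\le2d^2$. In the ball of radius $\theta\in(\frac12,1]$, a half-space $z\cdot\beta>\frac12$ occupies a fraction of the volume that is at most
\[
\epsilon=\frac{2\theta\,(1-1/(4\theta^2))^{(d+1)/2}}{\sqrt{2\pi(d+1)}} .
\]
Weighting by the radially decreasing function $1-|z|^2$ only lowers this fraction. Hence
\[
K_d^{-1}\ge\theta^d\Big(1-\frac{d\theta^2}{d+2}\Big)(1-2d^2\epsilon).
\]
Take $\theta^2=0.9$ for $37\le d\le47$, where the worst case is $d=37$. For $d\ge48$ take $\theta=1$; then $2d^2\epsilon<\frac12$.
\end{proof}

\begin{prop}\label{prop:cusp}
We have $\vol(Q)\ge\vol(A)/d$. Moreover
\begin{equation}\label{eq:cusp}
\vol(Q)\ge\vol(A)\,\eta^{1-d/2}/d
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[(i)] $0<\eta<1$ and $K_d(1-\eta)^{d/2}\le1$;
\item[(ii)] $0<\eta<\frac12$, some component $X$ of rank $k<d$ has only simple edges and satisfies $\ell_X=1$, and
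\[
\frac{2^{k/2}\sqrt{\delta_X}\,V_d}{I_{d-k}}\,(1-\eta)^{d/2}+K_d(1-2\eta)^{d/2}\le1 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
The first bound is the volume of $A\times[1,\infty)$.

For $z\in\R^d$, put $w_e=(1-|z-c_e|^2/r_e^2)_+$ and $w=\sum w_e$. By \eqref{eq:apart},
\begin{align*}
\sum_ew_e(w-w_e)r_e^2&\le\sum_{e<f}w_ew_f|c_e-c_f|^2\\
&\le w\sum_ew_e|z-c_e|^2=w\sum_ew_e(1-w_e)r_e^2 .
\end{align*}
Hence $w\le1$; this is Blichfeldt's inequality with unequal radii. Let $W_e$ be the finite group generated by the walls through $c_e$. The other walls are at distance at least $r_e/2$ from $c_e$, so $W_eA\supset c_e+r_e\Omega$. Integrating $w\le1$ over $A$ gives
\[
I_d\sum_er_e^d/|W_e|\le\vol(A).
\]

At height $y$, the hemisphere $e$ hides a part of $A$ of volume at most $V_d(r_e^2-y^2)_+^{d/2}/|W_e|$. So the hemispheres of radius at most $\rho$ together hide a fraction of $A$ that is at most $K_d(1-y^2/\rho^2)_+^{d/2}$.

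In case (ii), equation \eqref{eq:level} shows that either $r_e\le1/\sqrt2$, or $r_e=1$ and $c_e$ projects to one of the $\delta_X$ special vertices of $A_X$. Write $A=A_X\times A'$, and integrate $w\le1$ over $\{v\}\times A'$ for each special vertex $v$. This gives
\[
I_{d-k}\sum_{r_e=1}\frac1{|W_e|}\le\frac{\delta_X\vol(A')}{|W_X|}=2^{k/2}\sqrt{\delta_X}\,\vol(A).
\]
We use this for the hemispheres of radius $1$, and the previous estimate with $\rho^2=\frac12$ for the others.

In both cases the fraction hidden at height $y\ge\sqrt\eta$ is at most $\big((1-y^2)_+/(1-\eta)\big)^{d/2}$. Integrate the complementary fraction against $y^{-d-1}dy$ and put $u=y^{-2}$. We obtain
\[
\frac{\vol(Q)}{\vol(A)}\ge\frac{\eta^{-d/2}}d-\frac{(1-\eta)^{-d/2}}2\int_1^{1/\eta}(u-1)^{d/2}\,\frac{du}u .
\]
Since $(u-1)/u\le1-\eta$ on this interval, \eqref{eq:cusp} follows.
\end{proof}

For $14\le d\le36$, let $g_d=\log(\eta^{1-d/2}/d)$, where $\eta$ is the least value allowed in (i) by the first bounds of Lemma~\ref{lem:I}. Then $g_{d+1}-g_d<1$, and we have the lower bounds
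\begin{equation}\label{eq:g}
\begin{array}{c|ccccccccc}
d&14&15&16&18&19&23&25&29&36\\\hline
g_d&1.2&1.7&2.3&3.7&4.5&7.1&8.1&10.2&13.9
\end{array}
\end{equation}

\begin{cor}\label{cor:cusp}
If $Q$ is non-compact and $N\le16$, then $\vol(Q)>v_0$. The same holds if $T$ contains an affine diagram $X$ and $N\le N_0$, in each of the following cases.
\[
\begin{array}{c|cccccc}
h_X\le&6&8&10.25&12&16&18\\\hline
N_0&\infty&31&27&25&21&20
\end{array}
\qquad
\begin{array}{c|ccc}
X&\wt D_5&\wt D_6&\wt E_6\\\hline
N_0&36&31&27
\end{array}
\]
\end{cor}

\begin{proof}
Note that $N=d+2$. For $d\le14$ we have $\vol(A)\ge0.0554^d$. The bound $\vol(A)/d$ then suffices for $d\le13$, and \eqref{eq:g} suffices for $d=14$.

Now let $X\subset T$, and place the corresponding ideal vertex at $\infty$. If $x$ has height $y$, it projects to a point at distance exactly $sy$ from the walls of $X$, and at least $sy$ from all other walls. So $A_X$ has the smallest inradius among the factors of $A$. That is, $\ell_{X'}/h_{X'}\ge\ell_X/h_X$ for every component $X'$. Together with $\ell_{X'}\ge1$ this gives
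\[
\vol(A)\ge\nu(h)^d\qquad\text{whenever }h_X/\ell_X\le h .
\]

We prove the left table under the weaker hypothesis $h_X/\ell_X\le h$. For $14\le d\le36$, the lower bound $d\log\nu(h)+g_d$ for $\log\vol(Q)$ decreases with $d$. By \eqref{eq:nu} and \eqref{eq:g} it exceeds $-40.4$ at $d=\min(N_0-2,36)$. There remains the case $h=6$, $d\ge37$. For $d\le47$ take $\eta=(2\log160)/d$; the logarithm of the bound \eqref{eq:cusp} decreases with $d$ and exceeds $-39.4$ at $d=47$. For $d\ge48$ take $\eta=2\log(d+2)/d$; this logarithm has its minimum near $d=84$, where it exceeds $-38$.

If $\ell_X\ge\sqrt2$, the right table follows from the left one. If $\ell_X=1$, the values of $d$ not yet covered are treated by Proposition~\ref{prop:cusp}(ii) and Lemma~\ref{lem:I}, as follows.
\[
\begin{array}{c|cccc}
X&d&\eta&\text{left side in (ii)}&\log\vol(Q)\\\hline
\wt D_5&30,\dots,34&0.26&<0.94&>-40.47\\
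\wt D_6&26,\dots,29&0.26&<0.95&>-40.63\\
\wt E_6&24,25&0.285&<0.99&>-40.40
\end{array}
\]
In each row the left side in (ii) is largest at the first value of $d$, and the volume bound is smallest at the last.
\end{proof}

\section{The degrees of the tangent diagram}\label{sec:degrees}

From now on we assume that $\vol(Q)\le v_0$. By Corollary~\ref{cor:cusp}, the diagram $T$ contains none of
\[
\wt A_1,\dots,\wt A_5,\quad\wt B_3,\quad\wt C_2,\quad\wt C_3,\quad\wt D_4,\quad\wt G_2 .
\]

We also have $N\ge17$. For non-compact $Q$ this is Corollary~\ref{cor:cusp}. If $Q$ is compact, then $T$ contains a Lann\'er diagram. A dotted edge together with an adjacent edge dominates $[7,3]$, and every other Lann\'er diagram dominates a graph of Table~\ref{tab:sigma}. So $\sigma\le361$, and $N\ge20$ by Corollary~\ref{cor:cube}.

A node with three neighbors will be called a \emph{branch node}.

\begin{prop}\label{prop:degrees}
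The diagram $T$ has the following properties.
\begin{enumerate}
\item[(i)] Every node has at most three neighbors, and the edges at a branch node are simple.
\item[(ii)] There is no cycle of length at most $5$.
\item[(iii)] The non-simple edges have label $4$ or $5$, and no two of them meet. An edge with label $5$ is pendant. An edge with label $4$ is pendant or lies in a subdiagram $\wt F_4$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider $k$ edges at a node $i$, of total weight $2\beta$. The vectors $u_j=e_j-sx$ satisfy $(u_j,u_{j'})=(e_j,e_{j'})+1/\sigma$. The Cauchy--Schwarz inequality, applied to $u_i$ and the sum of the $k$ neighboring vectors, gives
\begin{equation}\label{eq:star}
\beta\le k/\sigma+\sqrt{k(1+1/\sigma)(1+k/\sigma)} .
\end{equation}
Let $2\beta_i$ be the total weight of all edges at $i$. Summing \eqref{eq:poisson} gives $N=\sum a_i(\beta_i-1)$. So if all degrees are at most $k$, then
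\begin{equation}\label{eq:N}
N\le k-\sigma+\sqrt{k(k+\sigma)(\sigma+1)} .
\end{equation}
The right side increases with $k$ and with $\sigma$.

\emph{Step 1: $\sigma>21$.} Suppose not. By Corollary~\ref{cor:cube} and fact (b), we have $\sigma>3.74$ and $N>44$. By fact (c) there is no label $5$. Fix a node, and let $k_1,k_2,k_3$ be the numbers of its edges of weight $1$, of weight $\sqrt2$, and of weight at least $\sqrt3$.

Take $k$ neighbors attached with weight $b$, and let $w$ be the total weight of the edges among them. Apply \eqref{eq:psd} to the vector equal to $tk$ at the node and to $1$ at these neighbors. This gives
\[
k\big(t(b-t)-(1+t)^2/\sigma\big)+w/k\le1 .
\]
For $b=1$, no four of the neighbors are pairwise unjoined, since there is no $\wt D_4$. By Tur\'an's theorem they span at least $k_1(k_1-3)/6$ edges. These have weight at least $\sqrt2$, since there is no $\wt A_2$. We take $t=1/5$. For $b=\sqrt2$ the neighbors are pairwise joined, since there is no $\wt C_2$, and we take $t=1/2$. For $k_3$ we use \eqref{eq:star}. The results are
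\[
k_1\le\frac{1.7072}{0.3957-1.44/\sigma},\qquad
k_2\le\frac{1.5}{0.957-2.25/\sigma},\qquad
k_3\le\frac{4(\sigma+1)}{3\sigma-4-4\sqrt3}.
\]
For $\sigma>13$ these give $(k_1,k_2,k_3)\le(5,1,1)$, and equality violates \eqref{eq:star}. We now bound the degree $k$ at the left end of each interval below, and bound $N$ by \eqref{eq:N} at the right end.
{\small
\[
\begin{array}{c|ccccccc}
\sigma&(3.74,3.8]&(3.8,4]&(4,4.5]&(4.5,6]&(6,10]&(10,13]&(13,21]\\\hline
k\le&227&145&68&33&15&10&6\\
N\le&724&469&228&121&69&53&44
\end{array}
\]}
Every column contradicts Corollary~\ref{cor:cube}.

\emph{Step 2: proof of \textup{(i)}.} There is no triangle, since a triangle is $\wt A_2$ or dominates $O_3$. Consider three edges at a node, not all simple. As there is no $\wt B_3$ or $\wt C_2$, they dominate $Y_1$, so $\sigma\le49$. Then $n\ge32$ by Corollary~\ref{cor:cube}, so there is no label $5$. As there is no $\wt G_2$, the three edges dominate $S_1$ or $S_2$, contrary to Step~1. Four simple edges at a node would form $\wt D_4$. This proves (i).

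\emph{Step 3: $\sigma>60$.} A branch node has $\beta_i=3/2$, and for the other nodes we use \eqref{eq:star} with $k=2$. This gives
\[
N\le\max\big(\sigma/2,\ (\sqrt2-1)\sigma+4.2\big).
\]
So $\sigma\le60$ would imply $N\le30$, contrary to Corollary~\ref{cor:cube}.

\emph{Step 4: proof of \textup{(ii)} and \textup{(iii)}.} A shortest cycle of length $4$ or $5$ would be affine or dominate $O_4$ or $O_5$. This proves (ii); in particular, every subtree of diameter at most $4$ is induced. Two adjacent non-simple edges would form $\wt C_2$ or dominate $[4,5]$.

Recall that $T$ is connected, that $N\ge17$, and that the ends of a non-simple edge have degree at most $2$. So an edge with label $6$ would lie in a $\wt G_2$. An edge of greater weight would make $T$ dominate $[7,3,3]$ or $[3,7,3]$. A non-pendant edge with label $5$ would make $T$ dominate $[3,5,3,3]$. All this is excluded by Step~3.

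Finally, a non-pendant edge with label $4$ is the middle of a path $[3,4,3]$. Since $N>6$, this path extends by an edge whose label is not $5$. That label is not $4$, since there is no $\wt C_3$. So we obtain $\wt F_4$.
\end{proof}

\section{Counting the nodes}\label{sec:count}

Let $Z\subset T$ be a connected subdiagram carrying a vector $y$ with
\[
y_i\ge1,\qquad\sum_{j\in Z\setminus\{i\}}b_{ij}y_j\ge2y_i\qquad(i\in Z),
\]
and put $h=\sum y_i$. We shall use affine diagrams, with $y=m$ and $h=h_Z$. We shall also use $Y_2$ with $y=(\phi,2,2,1,1)$, and $[5,3,3,3]$ with $y=(2\phi,4,3,2,1)$.

Let $C$ be the set of nodes outside $Z$ that are joined to $Z$, and let $R=T\setminus(Z\cup C)$. Since $Z$ is not elliptic, $R$ is elliptic by Lemma~\ref{lem:T}. Multiplying \eqref{eq:poisson} by $y_i$ and summing over $Z$ gives
\begin{equation}\label{eq:budget}
\sum_{c\in C}a_c\le2h .
\end{equation}
An \emph{input} is an edge $cj$ with $c\in C$ and $j\in R$. It is \emph{good} if $j$ is a leaf (or the only node) of its component in $R$, and is not the leaf adjacent to the branch node of a component $E_k$.

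\begin{lemma}\label{lem:count}
The following bounds hold.
\begin{enumerate}
\item[(i)] $|R|\le\frac{10}7\sum_{c\in C}a_c$.
\item[(ii)] If no two branch nodes of $T$ are adjacent, then $|R|$ is at most $0.84\sum_{c\in C}a_c$ plus the number of branch nodes in $C$.
\item[(iii)] Suppose that any two branch nodes of $T$ are at distance at least $3$, and that all non-simple edges are pendant. Give an input $cj$ the credit $a_c/4+1$ if it is good, and $a_c/2+3/2$ otherwise. Then $|R|$ is at most the total credit. If all inputs are good and equality holds, then each component of $R$ is of type $D$ and has a single input, ending at a leaf adjacent to its branch node.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R'$ be a component of $R$, with $k$ nodes. It has at least one input. Let $y\ge0$ be a vector on $R'$ with $\sum_{j\in R'\setminus\{i\}}b_{ij}y_j\le2y_i$ for all $i\in R'$. Multiply \eqref{eq:poisson} by $y_i$ and sum over $R'$. Since $a\ge0$, we get
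\begin{equation}\label{eq:input}
\sum_{\text{inputs }cj\text{ of }R'}a_cb_{cj}y_j\ge S,\qquad\text{where }S=2\sum_{i\in R'}y_i .
\end{equation}
We use the vectors below. The entry after a semicolon belongs to a leaf adjacent to the branch node.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{l|l|l}
R'&y&S\\\hline
A_1&(1)&2\\
A_2,\ B_2,\ H_2&(1,1)&4\\
A_k\ (k\ge3),\ F_4&(1,2,\dots,2,1)&4k-4\\
B_k\ (k\ge3)&(1,2,\dots,2,\sqrt2)&4k-6+2\sqrt2\\
H_3,\ H_4&(1,2,\phi),\ (1,2,3,\frac32\phi)&6+2\phi,\ 12+3\phi\\
D_k&(1,2,\dots,2,1;1)&4k-6\\
E_6&(1,\frac53,\frac73,\frac53,1;\frac43)&18\\
E_7&(1,\frac74,\frac52,2,\frac32,1;\frac54)&22\\
E_8&(1,2,3,\frac52,2,\frac32,1;\frac32)&29
\end{array}
\]
By Proposition~\ref{prop:degrees}, no input ends at a branch node of $R'$, at an inner node of $R'$ on a non-simple edge, or at the last node of $H_3$ or $H_4$. Let $\mu$ be the maximum of $y$ over the remaining nodes, and $\lambda$ its maximum over the remaining leaves. Then $\mu\le2$, except that $\mu=5/2$ for $E_8$. Also $\lambda=1$, except for $B_k$ $(k\ge3)$, $E_6$, $E_7$, $E_8$, where $\lambda=\sqrt2,\frac43,\frac54,\frac32$.

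(i) The table gives $k\mu\le\frac57S$, except for $A_3$, where the constant vector has this property. Hence $k\le\frac57\sum a_cb_{cj}$. The inputs at a given node $c$ have total weight at most $2$, and (i) follows.

(ii) Give an input $cj$ the credit $0.42a_c+\frac12$ if $c$ is a branch node, and $0.84a_c$ otherwise. A branch node in $C$ has at most two inputs and any other node at most one. So it suffices to show that $R'$ receives credit at least $k$.

An input from a branch node is simple and ends at a leaf of $R'$, so $b_{cj}y_j\le\lambda$. A non-simple input also ends at a leaf. Hence every input has $b_{cj}y_j\le\mu'$, where $\mu'=\max(\mu,\phi\lambda)\le2\lambda$. By \eqref{eq:input}, the credit is at least $0.42S/\lambda+\frac12$ if some input comes from a branch node, and at least $0.84S/\mu'$ otherwise. Both numbers are at least $k$ in every row of the table.

(iii) If $R'$ has a non-simple input $cj$, then $R'=\{j\}$ and $a_c>0$, so the credit exceeds $k=1$. Assume that all its inputs are simple. Then $y_j=1$ at the end of a good input, and $y_j\le2$ at the end of any input, because no two branch nodes are adjacent. Since $S\ge4k-6$, we get $k\le\frac14\sum a_cy_j+\frac32$. This proves the bound unless $R'$ has a single input and this input is good. It also gives strict inequality when there are several inputs.

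For a single good input we must show that $a_c\ge4k-4$, with equality only in the stated case. For $H_3$, $H_4$, $E_8$ the table gives $a_c>4k-4$. For the other types we apply \eqref{eq:input} to the following vectors, each equal to $1$ at the end of the input.
\begin{equation}\label{eq:single}
\renewcommand{\arraystretch}{1.15}
\begin{array}{l|l|l}
R'&y&a_c\ge\\\hline
A_k&(1,2,\dots,k)&k(k+1)\\
B_k&(1,2,\dots,k-1,k/\sqrt2)&k(k-1+\sqrt2)\\
D_k,\ \text{far leaf},\ k\ge5&(1,2,\dots,k-2,\frac{k-1}2;\frac{k-1}2)&k(k-1)\\
D_k,\ \text{other leaves}&(2,\dots,2,1;1)&4k-4\\
H_2&(1,2/\phi)&4.4\\
E_6&(1,2,3,2,1;2)&22\\
E_7,\ \text{leg of length }2&(1,2,3,\frac52,2,\frac32;\frac32)&27\\
E_7,\ \text{leg of length }3&(2,3,4,3,2,1;2)&34
\end{array}
\end{equation}
The type $F_4$ does not occur, since its non-simple edge is not pendant.
\end{proof}

\section{End of the proof}\label{sec:end}

We combine $N=|Z|+|C|+|R|$ with \eqref{eq:budget} and Lemma~\ref{lem:count}, for a succession of subdiagrams $Z$. Unless stated otherwise, the resulting bound on $N$ contradicts Corollary~\ref{cor:cusp}.

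\subsection*{Branch nodes are far apart}
Two adjacent branch nodes would give $Z=\wt D_5$, with $h=8$ and $|C|\le8$. Lemma~\ref{lem:count}(i) then yields $N\le6+8+\frac{160}7<37$, which is impossible.

So Lemma~\ref{lem:count}(ii) applies. A node of $Z$ has at most two neighbors in $C$. If it has two, it is a branch node and they are not. Hence
\[
N\le|Z|+2p+1.68h ,
\]
where $p$ is the number of nodes of $Z$ with a neighbor in $C$. Such a node is not a branch node of $Z$ and does not lie on an edge with label $5$. Nor is it an inner node of $Z$ that is adjacent to a branch node or lies on an edge with label $4$. We obtain the following bounds, where the last column uses the exclusion of $\wt B_4$.
\[
\begin{array}{c|ccccc}
Z&\wt D_6&\wt B_4&\wt B_5&Y_2&\wt F_4\\\hline
h\le&10&7.42&9.42&7.62&10.25\\
p\le&4&3&3&2&2\\
N\le&31&23&27&21&26
\end{array}
\]
All five are impossible; for $Y_2$ use $\sigma\le83$ and Corollary~\ref{cor:cube}. Thus branch nodes are at distance at least $3$, and all non-simple edges are pendant. From now on we use Lemma~\ref{lem:count}(iii).

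\subsection*{Every branch node carries a leaf}
Suppose that some branch node has no leaf as a neighbor. Since $\wt B_4$ and $Y_2$ are excluded, it is the center of a subdiagram $Z=\wt E_6$. Here $h=12$ and $|C|\le3$.

A node $c\in C$ with at most one input has credit at most $a_c/2+3/2$. A node $c$ with two inputs is a branch node. Its inputs end at distance at least $2$ from all other branch nodes, so they are good and its credit is $a_c/2+2$. For the same reason the case of equality in Lemma~\ref{lem:count}(iii) cannot occur. Therefore $N<7+3+12+6=28$, which is impossible.

Delete one leaf at each branch node. What remains is a path or a cycle, which we call the \emph{spine}. At most a third of its nodes are branch nodes of $T$, so it has at least $13$ nodes. A non-simple edge can only be an end edge of the spine. Note that an input ending at a non-branch node is now always good: in a component $E_k$ of $R$, the leaf adjacent to the branch node is a leaf of $T$.

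\subsection*{There is no label $5$}
Suppose that the spine begins with an edge with label $5$, and number its nodes $0,1,2,\dots$. The nodes $1$ and $2$ are not branch nodes. Let $Z=[5,3,3,3]$ consist of the nodes $0,\dots,4$, so that $h<13.24$.

If none of the nodes $3,4,5$ is a branch node, then $N\le5+1+h+\frac32<21$, and $\sigma\le246$ by Table~\ref{tab:sigma}. Otherwise exactly one of them is, and $\sigma\le190$. If it is $3$ or $4$, then $N\le5+2+h+\frac32<22$. If it is $5$, then $N\le5+1+h+2<22$. All cases contradict Corollary~\ref{cor:cube}.

\subsection*{Branch nodes lie near the ends}
Suppose that the least distance $L$ between two branch nodes is $3$, $4$ or $5$. Then $T$ contains $Z=\wt D_{L+4}$, with $h=2L+6$. The set $C$ has at most two nodes, each with at most one input.
\begin{itemize}
\item If $L=3$, then $h=12$ and $N\le8+2+12+3=25$.
\item If $L=4$, the inputs are good. Then $h=14$ and $N\le9+2+7+2=20$.
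\item If $L=5$, the inputs are good and do not end next to a branch node. Then $h=16$ and $N<10+2+8+2=22$.
\end{itemize}
Each case is impossible, so branch nodes are at distance at least $6$.

Suppose next that a branch node $v$ has at least three spine nodes on each side. Since $\wt B_5$ is excluded, $v$ is the center of a subdiagram $Z=\wt E_7$, with $h=18$. The inputs are good, so $N\le8+2+9+2=21$. By Corollary~\ref{cor:cusp} equality must hold. Then $R$ consists of two components $D_k$ and $D_{k'}$ with $k+k'=11$, whose branch nodes are at the positions $v+6$ and $v-6$ of the spine. Say $k\ge6$. Then there is an $\wt E_7$ with spine nodes $v+3,\dots,v+9$, and a $\wt D_{10}$ with spine nodes $v-7,\dots,v+1$. They are disjoint and unjoined, contrary to Lemma~\ref{lem:T}.

The diagram $T$ has signature $(n,1)$, so it is not a cycle. Hence the spine is a path, and every branch node is within distance $2$ of one of its ends.

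\subsection*{The last two dimensions}
Some branch node is at distance exactly $2$ from an end. Otherwise $T$ would be of type $A$, $B$, $D$, $\wt B$, $\wt C$ or $\wt D$. As there is no $\wt B_4$, the first eight spine nodes from that end and the leaf attached to the third form a subdiagram $Z=\wt E_8$. There are at most two branch nodes, so the spine has at least $15$ nodes, and a second branch node can only be among the last three.

Thus $C$ consists of the ninth spine node $c$, and $a_c\le60$. The diagram $R$ is connected, and its only input is a simple edge from $c$ to the tenth spine node $c'$. If $k=|R|\ge9$, then $R$ is of type $A$, $B$ or $D$, and \eqref{eq:single} gives $a_c\ge k(k-1)\ge72$. So $|R|\le8$, and $d=N-2$ is $15$ or $16$.

Place the ideal vertex of $Z$ at $\infty$. The components $X\ne Z$ have total rank $d-8\le8$. Each satisfies $\nu_X\ell_X\ge0.0886$, unless $X=\wt E_8$ and $\ell_X<2$. Without this exception, \eqref{eq:g} would give
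\[
\log\vol(Q)\ge8\log0.0554+(d-8)\log0.0886+g_d>-40.3 .
\]
Hence $n=17$, and the only other component is $X=\wt E_8$, with $\ell_X<2$.

Equation \eqref{eq:level} for $c$ and $Z$ reads $\ell_Z=r_c$. Since $r_c\le1\le\ell_Z$, we get $r_c=1$. The facet $c'$ is orthogonal to $Z$, so it is a wall and belongs to $X$. Now \eqref{eq:level} for $c$ and $X$ gives $\sum_{j\in X}m_jb_{cj}<2$. Therefore $cc'$ is the only edge from $c$ to $X$, and $c'$ is the extending node of $X$. So $Z\cup\{c\}\cup X$ is the diagram of $P$, and these $19$ facets bound a copy of $P$.

Any further facet of $Q$ would have non-positive product with all $19$ normals. It would lie in the closed cone over this copy of $P$, which contains no vector of positive norm. Thus $Q$ is isometric to $P$, and Theorem~\ref{thm:main} is proved. \qed

\section{The case of other lattices}

Theorem~\ref{thm:main} says that a lattice generated by reflections, in any dimension, has at least twice the covolume of $\PO(\II_{17,1})$. It is natural to expect that no hyperbolic lattice at all has smaller covolume than $\PO(\II_{17,1})$. This would follow from \cite{Bel04,BE} and the conjecture that minimal volumes are attained by arithmetic orbifolds \cite[\S5]{Bel14}. We do not prove it. Both of our volume estimates use the fact that the fundamental domain has no obtuse angle, and this has no evident substitute for a general lattice.

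\begin{thebibliography}{99}

\bibitem{All} D.~Allcock, \emph{Infinitely many hyperbolic Coxeter groups through dimension 19}, Geom. Topol. \textbf{10} (2006), 737--758.

\bibitem{Bel04} M.~Belolipetsky, \emph{On volumes of arithmetic quotients of $\mathrm{SO}(1,n)$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{3} (2004), 749--770.

\bibitem{Bel14} M.~Belolipetsky, \emph{Hyperbolic orbifolds of small volume}, Proceedings of the ICM (Seoul, 2014); arXiv:1402.5394.

\bibitem{BE} M.~Belolipetsky and V.~Emery, \emph{On volumes of arithmetic quotients of $\mathrm{PO}(n,1)^\circ$, $n$ odd}, Proc. Lond. Math. Soc. (3) \textbf{105} (2012), 541--570.

\bibitem{Bli} H.~F. Blichfeldt, \emph{The minimum value of quadratic forms, and the closest packing of spheres}, Math. Ann. \textbf{101} (1929), 605--608.

\bibitem{Bor} R.~E. Borcherds, \emph{Coxeter groups, Lorentzian lattices, and $K3$ surfaces}, Internat. Math. Res. Notices (1998), 1011--1031.

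\bibitem{CS} J.~H. Conway and N.~J.~A. Sloane, \emph{Sphere packings, lattices and groups}, third ed., Springer, 1999.

\bibitem{Eme} V.~Emery, \emph{Even unimodular Lorentzian lattices and hyperbolic volume}, J. Reine Angew. Math. \textbf{690} (2014), 173--177; arXiv:1201.5261.

\bibitem{GM} F.~W. Gehring and G.~J. Martin, \emph{Minimal co-volume hyperbolic lattices, I}, Ann. of Math. (2) \textbf{170} (2009), 123--161.

\bibitem{GZ} L.~Guo and F.~Zheng, \emph{Dimension bounds for finite-volume hyperbolic Coxeter polytopes}, arXiv:2611.01795.

\bibitem{Hil} T.~Hild, \emph{The cusped hyperbolic orbifolds of minimal volume in dimensions less than ten}, J. Algebra \textbf{313} (2007), 208--222.

\bibitem{Jac} M.~Jacquemet, \emph{The inradius of a hyperbolic truncated $n$-simplex}, Discrete Comput. Geom. \textbf{51} (2014), 997--1016.

\bibitem{Kar} R.~Karasev, \emph{Rogers's proof of Vaaler's theorem}, arXiv:2505.16247.

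\bibitem{Kho} A.~G. Khovanskii, \emph{Hyperplane sections of polyhedra, toroidal manifolds, and discrete groups in Lobachevskii space}, Funct. Anal. Appl. \textbf{20} (1986), 41--50.

\bibitem{Kol} A.~Kolpakov, \emph{Linear programming certificates for dimension bounds of hyperbolic Coxeter polytopes}, arXiv:2611.31913.

\bibitem{MM} T.~H. Marshall and G.~J. Martin, \emph{Minimal co-volume hyperbolic lattices, II}, Ann. of Math. (2) \textbf{176} (2012), 261--301.

\bibitem{Mey} R.~Meyerhoff, \emph{The cusped hyperbolic $3$-orbifold of minimum volume}, Bull. Amer. Math. Soc. \textbf{13} (1985), 154--156.

\bibitem{Pro} M.~N. Prokhorov, \emph{The absence of discrete reflection groups with noncompact fundamental polyhedron of finite volume in Lobachevskii space of large dimension}, Math. USSR-Izv. \textbf{28} (1987), 401--411.

\bibitem{Rog} C.~A. Rogers, \emph{The packing of equal spheres}, Proc. London Math. Soc. (3) \textbf{8} (1958), 609--620.

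\bibitem{Sie} C.~L. Siegel, \emph{Some remarks on discontinuous groups}, Ann. of Math. (2) \textbf{46} (1945), 708--718.

\bibitem{Vin84} E.~B. Vinberg, \emph{The absence of crystallographic groups of reflections in Lobachevsky spaces of large dimension}, Trudy Moskov. Mat. Obshch. \textbf{47} (1984), 68--102.

\bibitem{Vin85} E.~B. Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys \textbf{40} (1985), 31--75.

\end{thebibliography}

\end{document}
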